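# Every convex body has a centrally symmetric part of relative volume (5/8)ⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fáry–Rédei conjecture predicts that every convex body $K\subset\mathbb R^n$ contains a centrally symmetric subset of volume at least of order $(2/e)^n|K|$, the simplex being extremal. The classical lower bound is $2^{-n}|K|$. The only exponential improvement known to us rests on the solution of the slicing problem and, as stated, has base $0.5001$. We prove a sharp inequality between the twofold and threefold convolutions of $1_K$. It gives the base $16/27$ by elementary means, and a base greater than $5/8$ when combined with the sharp bound on the isotropic constant. Both bounds hold at the centroid. Consequently the Blaschke body satisfies $|\nabla K|\le(8/5)^{n/(n-1)}|K|$. We also show that one constant governs the optimal-centre, centroid, functional and Blaschke versions of the problem, and we obtain the conjectured rate $2/e$ for bodies with the symmetries of a simplex.

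## 1. Introduction

For a convex body $K\subset\mathbb R^n$, the Kövner–Besicovitch measure of symmetry is

$$m(K)=\max_{y}\frac{|K\cap(y-K)|}{|K|}.$$

It is the relative volume of the largest centrally symmetric subset of $K$. The Blaschke body $\nabla K$ is the origin-symmetric body with surface area measure $\frac12(S_K+S_{-K})$. Put

$$m_n=\min_K m(K),\qquad M_n=\max_K\frac{|\nabla K|}{|K|}.$$

Böröczky, Bárány, Makai and Pach [2] proved that $M_n\le m_n^{-1/(n-1)}$. Saroglou [11] showed that the two problems have the same extremal bodies and that

$$M_n=m_n^{-1/(n-1)}\qquad(n\ge2).\tag{1}$$

The simplex is conjectured to be extremal, and this is known in the plane [1]. Fáry and Rédei [4] computed its measure of symmetry, which is $(\sqrt3+o(1))(2/e)^{n+1}$.

### Previous lower bounds

- Stein [12] proved that $m_n>2^{-n}$. Milman and Pajor [8] proved that $|K\cap-K|\ge2^{-n}|K|$ when $K$ is *centred*, that is, has its centroid at the origin.
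- Huang, Slomka, Tkocz and Vritsiou [6] improved both bounds by a factor $e^{c\sqrt n}$, using thin-shell estimates.
- Campos, van Hintum, Morris and Tiba [3] proved that $m(K)\ge 2^{-n}\exp\big(n/(2^{15}L_K^2)\big)$, with a similar bound at the centroid.

Here $L_K=(\det\operatorname{Cov}K)^{1/(2n)}|K|^{-1/n}$ is the isotropic constant, and $\operatorname{Cov}K$ is the covariance matrix of the uniform distribution on $K$. Klartag and Lehec [7], using a bound of Guan, proved that $L_K$ is bounded. Hence [3] gives an exponential improvement on $2^{-n}$.

A recent preprint of OpenAI [9, Theorem 1.2] proves that $h(f)\ge n+\frac12\log\det\operatorname{Cov}f$ for every log-concave probability density $f$ on $\mathbb R^n$, where $h$ is differential entropy. For the uniform density on $K$ this says

$$L_K\le 1/e.\tag{2}$$

With (2), the theorem of [3] has base $0.5001\ldots$. Optimizing the constants in its proof gives $\max_{k=2,4,8,\dots}\frac12(ek/2\pi)^{1/(2k-2)}$, which is less than $0.55$.

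### New results

**Theorem 1.** *Let $K\subset\mathbb R^n$ be a centred convex body. Then:*

*(i)* $\;|K\cap-K|\ge(16/27)^n|K|$.

*(ii)* $\;|K\cap-K|\ge c_*^{\,n}|K|$, *where*

$$c_*=\left[\Big(\frac{16}{27}\Big)^5\sqrt{\frac e{8\pi}}\right]^{1/8}=0.6274\ldots>\frac58 .$$

*In particular $m_n>(5/8)^n$, and $M_n<(8/5)^{n/(n-1)}$ for $n\ge2$.*

Part (i) uses no information on isotropic constants, and its base $0.5925\ldots$ already exceeds all of those above. Part (ii) uses (2). This is the only use of [9] in the paper.

The main new ingredient is the following sharp inequality.

**Theorem 2 (three-point inequality).** *For every convex body $K\subset\mathbb R^n$,*

$$\big|\{(a,b)\in K\times K:\ -a-b\in K\}\big|\le\Big(\frac98\Big)^n|K\cap-K|^2 .$$

*Equality holds for $K=[-1,2]^n$.*

The next theorem extends the equivalence (1), at the level of exponential rates, to prescribed centres and to functions. When $0\in\operatorname{int}K$, put

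$$Z(K)=\min_{\xi\in\mathbb R^n}\int_Ke^{\langle\xi,x\rangle}\,dx .$$

If $K$ is centred then $Z(K)=|K|$. In general, $Z(K)$ is at least the smallest volume cut from $K$ by a half-space containing $0$.

**Theorem 3.** *The limit $\mathsf m=\lim_{n\to\infty}m_n^{1/n}$ exists, and $M_n\to1/\mathsf m$. In every dimension $n$:*

*(a) $|K\cap-K|\ge\mathsf m^nZ(K)$ for every convex body $K$ with $0\in\operatorname{int}K$;*

*(b) $\int\sqrt{f(x)f(-x)}\,dx\ge\mathsf m^n$ for every log-concave probability density $f$ with mean $0$.*

*Neither statement holds in all dimensions with a larger constant. Moreover $c_*\le\mathsf m\le2/e$, so that*

$$1.359<\frac e2\le\lim_{n\to\infty}M_n\le\frac1{c_*}<1.594 .$$

Finally, we obtain the conjectured bound, up to a factor $O(\sqrt n)$, for a class that contains the simplex.

**Theorem 4.** *If a convex body $K\subset\mathbb R^n$ is invariant under the symmetry group of a regular simplex, then*

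$$m(K)\ge\frac{2^n\,n!}{(n+1)^{n+1}}=(1+o(1))\frac{\sqrt{2\pi}}{e\sqrt n}\Big(\frac2e\Big)^n .$$

We do not prove the Fáry–Rédei conjecture. For general bodies the gap between $0.6274\ldots$ and $2/e=0.7357\ldots$ remains open.

The interpretation of $|K\cap(y-K)|$ as the density of a sum of two random points is central to [6]. The idea of comparing it with the density of a longer sum comes from [3], where the comparison uses only log-concavity. Here the comparison is driven by Theorem 2, which is proved by a fibrewise symmetrization in the spirit of Steiner's.

### Notation

Let $G_k=1_K*\dots*1_K$, with $k$ factors. By Prékopa's theorem $G_k$ is log-concave, and it is continuous for $k\ge2$. Put $T_k=G_k(0)$.

Give the subspace

$$E_k=\{(x_1,\dots,x_k)\in(\mathbb R^n)^k:\ x_1+\dots+x_k=0\}$$

the measure $dx_1\cdots dx_{k-1}$. Permutations of the components preserve this measure, because they are linear maps of finite order. Then

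$$T_k=|K^k\cap E_k|,\qquad T_2=|K\cap-K| .$$

In this notation Theorem 2 says that $T_3\le(9/8)^nT_2^2$.

## 2. Proof of Theorem 2

Let $I=K\cap-K$. Write a point of $E_3$ as $(y+d,\ y-d,\ -2y)$. This change of variables has Jacobian $2^n$, so

$$T_3=2^n\int_{\mathbb R^n}|A_d|\,\mathrm dd,\qquad A_d=\{y:\ y+d\in K,\ y-d\in K,\ -2y\in K\}.$$

Each $A_d$ is compact and convex. If $y,y'\in A_d$ and $w=y-y'$, then convexity of $K$ gives

$$\tfrac23(w\pm d)=\tfrac23(y\pm d)+\tfrac13(-2y')\in K .$$

Exchanging $y$ and $y'$ shows that $\frac23(-w\pm d)\in K$ as well. Hence both $w+d$ and $w-d$ lie in $\frac32I$. That is,

$$A_d-A_d\subset B_d:=\{w:\ w+d\in\tfrac32I,\ w-d\in\tfrac32I\}.$$

The Brunn–Minkowski inequality gives $2^n|A_d|\le|A_d-A_d|\le|B_d|$. Therefore

$$T_3\le\int_{\mathbb R^n}|B_d|\,\mathrm dd=2^{-n}\,\big|\tfrac32I\big|^2=\Big(\frac98\Big)^n|I|^2 .$$

For $K=[-1,2]\subset\mathbb R$, the set $K^3\cap E_3$ is a triangle of area $9/2$, and $|I|=2$. So equality holds, and it persists for Cartesian powers. ∎

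Applying Theorem 2 to the translate $K-z$ gives the pointwise inequality

$$G_3(3z)\le\Big(\frac98\Big)^nG_2(2z)^2\qquad(z\in\mathbb R^n).\tag{3}$$

## 3. From three points to many

Throughout this section $0\in\operatorname{int}K$. We treat the two factors on the right of (3) differently. One is bounded using log-concavity, and the other stays inside a convolution. The effect is to replace three summands by two.

**Lemma 5.** *For every integer $j\ge2$,*

$$T_{3j}\le\Big(\frac23\Big)^n\Big(\frac{27}{16}\Big)^{jn}\,T_2^{\,j}\;T_{2j}.$$

*Proof.* Since $G_{3j}=G_3^{*j}$ and $G_{2j}=G_2^{*j}$,

$$T_{3j}=3^{n(j-1)}\int_{E_j}\prod_{i=1}^jG_3(3z_i),\qquad T_{2j}=2^{n(j-1)}\int_{E_j}\prod_{i=1}^jG_2(2z_i).$$

On $E_j$ we have $\sum z_i=0$, so log-concavity gives $\prod_iG_2(2z_i)\le G_2(0)^j=T_2^{\,j}$. By (3),

$$\prod_iG_3(3z_i)\le\Big(\frac98\Big)^{jn}T_2^{\,j}\prod_iG_2(2z_i)\qquad\text{on }E_j .$$

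Integrating gives $T_{3j}\le(3/2)^{n(j-1)}(9/8)^{jn}\,T_2^{\,j}\,T_{2j}$, which is the claim. ∎

**Lemma 6.** $\;T_4\le(4/3)^n\,T_2\,T_3$.

*Proof.* The uniform distribution on $K^4\cap E_4$ is invariant under permutations, and its four components sum to zero. Hence each component has mean zero. The first component has density $1_K(x)G_3(-x)/T_4$. By Jensen's inequality, for every $\theta\in\mathbb R^n$,

$$T_4\le\int_KG_3(-x)\,e^{\frac23\langle\theta,x\rangle}\,dx .\tag{4}$$

The concave function $\log G_2$ is finite near $0$. Choose $\theta$ to be a supergradient of it at $0$, so that $G_2(y)\le T_2\,e^{\langle\theta,y\rangle}$ for all $y$. By (3),

$$G_3(-x)\le\Big(\frac98\Big)^nG_2(-\tfrac23x)^2\le\Big(\frac98\Big)^nT_2\,e^{-\frac23\langle\theta,x\rangle}\,G_2(-\tfrac23x).$$

Insert this in (4) and substitute $y=\frac23x$. This gives

$$T_4\le\Big(\frac{27}{16}\Big)^nT_2\int_{\frac23K}G_2(-y)\,dy=\Big(\frac{27}{16}\Big)^nT_2\,|P|,$$

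where $P=(\frac23K\times K\times K)\cap E_3$.

The three images of $P$ under cyclic permutations of the components have equal volume. Their Minkowski average lies in $(\frac89K)^3\cap E_3$, because $\frac13(\frac23+1+1)=\frac89$. The Brunn–Minkowski inequality in the $2n$-dimensional space $E_3$ therefore gives $|P|\le(8/9)^{2n}T_3$. Finally, $\frac{27}{16}\cdot\frac{64}{81}=\frac43$. ∎

Now apply, in order, Theorem 2, Lemma 6, and Lemma 5 with $j=2$ and $j=3$. We obtain

$$T_4\le\Big(\frac32\Big)^nT_2^3,\qquad T_6\le\Big(\frac{27}{16}\Big)^{2n}T_2^5,\qquad T_9\le\Big(\frac23\Big)^n\Big(\frac{27}{16}\Big)^{5n}T_2^8 .\tag{5}$$

We also need a lower bound for $T_k$. The function $\xi\mapsto\int_Ke^{\langle\xi,x\rangle}dx$ is smooth and convex, and it tends to infinity because $0\in\operatorname{int}K$. Let $\xi$ be its minimizer, and put

$$Z=Z(K),\qquad p(x)=Z^{-1}e^{\langle\xi,x\rangle}1_K(x).$$

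The gradient vanishes at $\xi$, so the probability density $p$ has mean zero. Let $\Sigma$ be its covariance matrix. If $K$ is centred, then $\xi=0$, $Z=|K|$ and $\Sigma=\operatorname{Cov}K$.

**Lemma 7.** *For $k\ge2$,*

$$\frac{Z^k}{(2\pi ek)^{n/2}\sqrt{\det\Sigma}}\le T_k\le Z^k\|p\|_\infty .$$

*In particular, $T_k^{1/k}\to Z$ as $k\to\infty$.*

*Proof.* On $E_k$ we have $\prod_ie^{\langle\xi,x_i\rangle}=1$. Hence $T_k=Z^kq(0)$, where $q=p^{*k}$. The upper bound follows from $\|q\|_\infty\le\|p\|_\infty$.

The density $q$ is log-concave, with mean $0$ and covariance $k\Sigma$. Jensen's inequality gives $\log q(0)\ge\int q\log q=-h(q)$. The Gaussian maximizes entropy for a given covariance, so $h(q)\le\frac12\log\det(2\pi ek\Sigma)$. ∎

## 4. Proof of Theorem 1

Let $K$ be centred.

**(i)** Take $j$-th roots in Lemma 5 and let $j\to\infty$, with $K$ fixed. By Lemma 7,

$$|K|^3\le\Big(\frac{27}{16}\Big)^n\,T_2\,|K|^2 .$$

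This is (i).

**(ii)** Since $\sqrt{\det\operatorname{Cov}K}=L_K^n|K|$, Lemma 7 with $k=9$ gives

$$T_9\ge(18\pi eL_K^2)^{-n/2}|K|^8 .$$

Comparing this with the last inequality of (5), we get

$$\left(\frac{|K\cap-K|}{|K|}\right)^8\ge\left[\Big(\frac{16}{27}\Big)^5\frac1{\sqrt{8\pi e}\,L_K}\right]^n .\tag{6}$$

Inequality (6) holds for every centred body and does not depend on (2). By (2), its right side is at least $c_*^{8n}$. Numerically,

$$c_*^8>0.07307\times0.3287>0.0240>0.0233>(5/8)^8 .$$

The bound on $m_n$ follows by translation invariance, and the bound on $M_n$ follows from (1). ∎

## 5. Proof of Theorem 3

Since $m(K\times L)=m(K)\,m(L)$, we have $m_{n+k}\le m_nm_k$. By Fekete's lemma, $m_n^{1/n}$ converges to its infimum $\mathsf m$. Thus

$$m_d\ge\mathsf m^d\qquad\text{for every }d.\tag{7}$$

Theorem 1 gives $\mathsf m\ge c_*$, and (1) gives $M_n\to1/\mathsf m$.

**(a)** For $N\ge2$, consider the convex body $K_N=K^N\cap E_N$, which has dimension $n(N-1)$ and volume $T_N$.

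The function $y\mapsto|K_N\cap(y-K_N)|$ on $E_N$ is log-concave and invariant under permutations of the components. The average of all permutations of any $y\in E_N$ is $0$. Hence this function is maximal at $0$.

Every component of a point of $K_N\cap-K_N$ lies in $K\cap-K$. So (7) gives

$$\mathsf m^{n(N-1)}\,T_N\le|K_N\cap-K_N|\le|K\cap-K|^{N-1}.$$

Taking $N$-th roots and applying Lemma 7 proves (a).

**(b)** After a change on a null set, write $f=e^{-V}$ with $V$ convex and lower semicontinuous. Then $V$ is bounded below and tends to infinity at infinity, and $h=\int Vf$ is finite. Fix $\varepsilon>0$ and define

$$C_N=\Big\{x\in(\mathbb R^n)^N:\ \sum_iV(x_i)\le N(h+\varepsilon)\Big\}.$$

The mean $0$ is an interior point of the support of $f$, so $V$ is continuous there. Jensen's inequality gives $V(0)\le h$. Thus $C_N$ is a convex body with $0$ in its interior.

By convexity and permutation invariance, the minimum defining $Z(C_N)$ is attained at a vector of the form $(\theta,\dots,\theta)$, where $\theta$ may depend on $N$. Hence $Z(C_N)\ge|A_N|$, where

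$$A_N=\Big\{x:\ \Big|\sum_iV(x_i)-Nh\Big|\le N\varepsilon,\quad\Big\langle\theta,\sum_ix_i\Big\rangle\ge0\Big\}.$$

Under the product density $f^{\otimes N}$, the first condition has probability tending to $1$, by the law of large numbers. The second has probability at least $1/e$. This is Grünbaum's inequality [5] in its standard log-concave form: a closed half-space containing the mean of a log-concave probability measure has measure at least $1/e$.

So $A_N$ has probability at least $1/3$ for large $N$. On $A_N$ the product density is at most $e^{-N(h-\varepsilon)}$, and therefore

$$Z(C_N)\ge\tfrac13e^{N(h-\varepsilon)} .$$

On $C_N\cap-C_N$ we have $\prod_i\sqrt{f(x_i)f(-x_i)}\ge e^{-N(h+\varepsilon)}$. Applying (a) in dimension $nN$ gives

$$\Big(\int\sqrt{f(x)f(-x)}\,dx\Big)^N\ge e^{-N(h+\varepsilon)}\,|C_N\cap-C_N|\ge\tfrac13e^{-2N\varepsilon}\,\mathsf m^{nN}.$$

Take $N$-th roots, let $N\to\infty$, and then let $\varepsilon\to0$. This proves (b).

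**Optimality.** Suppose that (a) or (b) holds in all dimensions with a constant $c$. Apply it to centred bodies, or to their uniform densities. This gives $m_n\ge c^n$ for all $n$, so $c\le\mathsf m$.

Finally, the density $f(x)=e^{-x-1}1_{[-1,\infty)}(x)$ on $\mathbb R$ has mean zero and satisfies $\int\sqrt{f(x)f(-x)}\,dx=2/e$. By (b), $\mathsf m\le2/e$. ∎

## 6. Proof of Theorem 4

Put $N=n+1$. We may assume that $K$ lies in $H=\{x\in\mathbb R^N:\sum x_i=0\}$ and is invariant under permutations of the coordinates. We measure volume in $H$ by $dx_1\cdots dx_n$. We shall find a large regular permutohedron inside $K$.

**An upper bound for $|K|$.** Let $W=\{x\in H:\ x_1\ge\dots\ge x_N\}$. The linear map $x\mapsto g$ given by $g_l=x_l-x_{l+1}$, $1\le l\le n$, sends $W$ onto $\mathbb R^n_+$ and has determinant $N$. Let $B$ be the image of $K\cap W$. Then $|K|=N!\,|B|/N=n!\,|B|$.

Let $\bar g$ be the centroid of $B$, and put $\Pi=\prod_l\bar g_l$. The linear function $\ell(g)=\sum_lg_l/\bar g_l$ has mean $n$ on $B$. Choose $t$ so that the simplex $\{g\in\mathbb R_+^n:\ell(g)\le t\}$ has volume $|B|$, that is, $t^n\Pi/n!=|B|$.

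Among subsets of $\mathbb R^n_+$ of this volume, the simplex minimizes the mean of $\ell$. Its mean is $nt/N$, so $t\le N$. Hence

$$|K|\le N^n\,\Pi .\tag{8}$$

**A majorization.** Let $\bar x\in K\cap W$ be the point with gaps $\bar g$. Explicitly,

$$\bar x=\sum_{l=1}^n\bar g_l\Big(e_1+\dots+e_l-\frac lN(1,\dots,1)\Big).$$

For $1\le k\le n$ this gives

$$\sum_{i\le k}\bar x_i=\frac{k(N-k)}N\sum_{l=1}^n\Lambda_k(l)\,\bar g_l,\qquad\Lambda_k(l)=\min\Big\{\frac lk,\ \frac{N-l}{N-k}\Big\}.$$

With $a_k=k!/k^k$, we have $\prod_l\Lambda_k(l)=a_ka_{N-k}$. The ratio $a_{k+1}/a_k=(1+1/k)^{-k}$ is decreasing, so $(a_k)$ is log-concave. Hence $a_ka_{N-k}\ge a_1a_n=n!/n^n$. The arithmetic–geometric mean inequality now yields

$$\sum_{i\le k}\bar x_i\ge\frac{k(N-k)}N\,(n!\,\Pi)^{1/n}=r\,\frac{k(N-k)}2,\qquad r:=\frac2N\,(n!\,\Pi)^{1/n}.$$

The right side is the $k$-th partial sum of the point $y\in W$ with $y_i=r\big(\frac{N+1}2-i\big)$. Thus $\bar x$ majorizes $y$. By Rado's theorem (see [10]), $y$ is a convex combination of permutations of $\bar x$. So $K$ contains the convex hull $Q$ of the permutations of $y$.

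**Conclusion.** Since $-y$ is a permutation of $y$, we have $Q=-Q$. The body $Q$ is a translate of $r$ times the standard permutohedron, whose volume in our normalization is $N^{N-2}$ (see [10]). Hence

$$|Q|=N^{n-1}r^n=\frac{2^n\,n!\,\Pi}N .$$

Together with (8), this gives $m(K)\ge|Q|/|K|\ge2^nn!/N^{n+1}$. Stirling's formula gives the asymptotic form. ∎

## 7. The remaining gap

Theorem 2 is the case $k=3$ of the inequality

$$T_k\le\left(\frac{k^{k-1}}{2^{k-1}(k-1)!}\right)^nT_2^{\,k-1},$$

which is an equality for $K=[-1,k-1]^n$. We do not know whether it holds for $k\ge4$. For $k=4$ it would replace the constant $3/2$ in (5) by $4/3$. By Lemma 7, its validity for infinitely many $k$ would give $\mathsf m=2/e$ and $M_n\to e/2$.

## References

1. A. S. Besicovitch, *Measure of asymmetry of convex curves*, J. London Math. Soc. 23 (1948).
2. K. Böröczky, I. Bárány, E. Makai Jr. and J. Pach, *Maximal volume enclosed by plates and proof of the chessboard conjecture*, Discrete Math. 60 (1986).
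3. M. Campos, P. van Hintum, R. Morris and M. Tiba, *Towards Hadwiger's conjecture via Bourgain slicing*, Int. Math. Res. Not. (2024); arXiv:2206.11227.
4. I. Fáry and L. Rédei, *Der zentralsymmetrische Kern und die zentralsymmetrische Hülle von konvexen Körpern*, Math. Ann. 122 (1950).
5. B. Grünbaum, *Partitions of mass-distributions and of convex bodies by hyperplanes*, Pacific J. Math. 10 (1960).
6. H. Huang, B. A. Slomka, T. Tkocz and B.-H. Vritsiou, *Improved bounds for Hadwiger's covering problem via thin-shell estimates*, J. Eur. Math. Soc. 24 (2022); arXiv:1811.12548.
7. B. Klartag and J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).
8. V. D. Milman and A. Pajor, *Entropy and asymptotic geometry of non-symmetric convex bodies*, Adv. Math. 152 (2000).
9. OpenAI, *A sharp entropy bound and the simplex inequality for isotropic constants*, preprint, 5 October 2026, github.com/openai/math.
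10. A. Postnikov, *Permutohedra, associahedra, and beyond*, Int. Math. Res. Not. (2009).
11. C. Saroglou, *On the equivalence between two problems of asymmetry on convex bodies*, Discrete Comput. Geom. 54 (2015).
12. S. Stein, *The symmetry function in a convex body*, Pacific J. Math. 6 (1956).
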